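\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}{Claim}

\def\GS{\operatorname{GS}}
\def\VC{\operatorname{VC}}
\def\NFOP{\operatorname{NFOP}}
\def\err{\operatorname{err}}
\def\F{\mathbb{F}}
\def\N{\mathbb{N}}
\def\Ca{\mathbf{C}}
\def\cH{\mathcal{H}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cU{\mathcal{U}}
\def\eps{\varepsilon}

\begin{document}

\title{Latin ladders and strong higher arity stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize strong $(k-1)$-stability of $k$-partite $k$-hypergraphs by excluded configurations, for every $k\geq 2$. A hereditary family closed under blow-ups satisfies the strong stable regularity lemma of Chernikov and Towsner if and only if it contains no \emph{Latin ladder}, a pattern of edges and non-edges arranged along partial Latin hypercubes at infinitely many scales. Uncountably many ladders are needed: the strongly $2$-stable families form a complete coanalytic set, so no Borel condition describes them. In $\F_p^n$, on the other hand, one ladder is enough. For $d<p$ and sets of bounded $\VC_d$-dimension, Green--Sanders sets are the only obstruction to a degree $d$ arithmetic regularity lemma without irregular atoms.
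\end{abstract}

\maketitle

\section{Introduction}

Consider the half-graph $x<y$ on $[0,1]^2$, and cut $[0,1]$ into $2^j$ equal intervals. On one side of the diagonal there is a matching of small squares which are full of edges, and on the other side a matching of small squares which contain none. As $j$ grows, no fixed partition can tell the two matchings apart. Each of them covers half of the vertices, so discarding a few vertices does not remove them. This is why the half-graph needs irregular pairs, and by the stable regularity lemma of Malliaris and Shelah \cite{MS14} it is the only obstruction for graphs.

Our first result identifies the obstructions in every arity. A \emph{$k$-hypergraph} is a subset $E$ of a product $X_1\times\dots\times X_k$ of finite non-empty sets, and we identify it with its characteristic function. The \emph{$i$-th face} of a tuple is obtained by omitting its $i$-th coordinate, and $X_{-i}=\prod_{j\neq i}X_j$ is the set of $i$-th faces. Subsets of $X_{-i}$ are also viewed as subsets of the whole product, and $\mu$ denotes normalized counting measure. We call a family of $k$-hypergraphs \emph{strongly $(k-1)$-stable} if it satisfies the strong $(k-1)$-stable regularity of \cite[Definition 3.1]{CT25}:
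\begin{quote}
for every $\eps>0$ and $F:\N\to(0,1]$ there is $N$ such that each member admits partitions $X_{-i}=S_{i,0}\sqcup\dots\sqcup S_{i,b_i}$, with $b=\max_i b_i\leq N$ and $\mu(S_{i,0})<\eps$, for which the density of $E$ on every non-empty \emph{cell} $\bigcap_i S_{i,j_i}$ with all $j_i>0$ is less than $F(b)$ or greater than $1-F(b)$.
\end{quote}
A \emph{pullback} of $E$ is its preimage under a product of maps $X_i'\to X_i$, and a family is \emph{closed} if it contains all pullbacks of its members. So closed means hereditary and closed under blow-ups. Taking the closure of a family amounts to allowing weights on the vertices.

The matchings in the half-graph generalize as follows. A set of $k$-tuples is \emph{Latin} if no two of its elements differ in exactly one coordinate. For $k=2$ this is a matching, and for $k=3$ it is a partial Latin square.

\begin{definition}\label{def:ladder}
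Let $q_1,q_2,\ldots\geq 2$ be integers, let $\Sigma_j=[q_1]\times\dots\times[q_j]$ be the set of words of length $j$, and let $m_j=|\Sigma_j|$. A \emph{Latin ladder} of density $\delta>0$ consists of Latin sets $L_j^0,L_j^1\subseteq\Sigma_j^k$, for $j\geq 1$, such that:
\begin{itemize}
\item $|L_j^0|=|L_j^1|\geq\delta m_j^{k-1}$;
\item every tuple in $\Sigma_{j-1}^k$ has equally many extensions in $L_j^0$ and in $L_j^1$.
\end{itemize}
A hypergraph $E\subseteq\Sigma_s^k$ \emph{realizes} the ladder \emph{to height $s$} if one can mark at most $\frac{\delta}{2}m_s^{k-1}$ faces in total so that $E(a)=c$ whenever $a$ has no marked face and extends an element of $L_j^c$ with $j\leq s$. A family \emph{contains} the ladder if, for every $s$, some member realizes it to height $s$.
\end{definition}

For a fixed ladder and height this singles out finitely many finite hypergraphs, so omitting a ladder is a condition on excluded sub-hypergraphs. We show (Theorem \ref{thm:ladder}):
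\begin{quote}
a closed family of $k$-hypergraphs is strongly $(k-1)$-stable if and only if it contains no Latin ladder.
\end{quote}

The problem goes back to Terry and Wolf \cite{TW21b}. They proved that $\NFOP_2$ characterizes regularity with ``linear error'' for $3$-hypergraphs, and asked for an order property characterizing the more demanding ``binary error''. They found two obstructions to the latter, the half-simplex and the Green--Sanders hypergraphs $\GS_p$, and abstracted from them a sufficient condition for failure \cite[Chapter 7]{TW21b}. Chernikov and Towsner \cite{CT25} introduced strong stable regularity, which implies binary error, and established it for averages of cylinder intersections. They also showed that the common sub-hypergraphs of the half-simplex and $\GS_3$ are strongly $2$-stable, so that no single excluded family can characterize the notion. They left open the problem of finding a combinatorial characterization. The known obstructions are all ladders, with no marked faces.

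\begin{example}\label{ex:ladders}
\begin{enumerate}
\item For the half-graph take $q_j=2$ and $\delta=1/2$, with $L_j^1=\{(u0,u1)\}$ and $L_j^0=\{(u1,u0)\}$, where $u$ ranges over $\Sigma_{j-1}$.
\item For the half-simplex $x+y+z\geq1$ take $q_j=6$ and $\delta=1/4$, and read words as integers in $[0,6^j)$. Let $L_j^1$ consist of the triples with $a+b+c=6^j$ in which the last digit of $a$ is at least $3$. Obtain $L_j^0$ by replacing $a$ with $a-3$.
\item For $\GS_3$, in any arity, take $\Sigma_j=\F_3^j$ and $\delta=1$, and let $L_j^c$ consist of the tuples with sum $(0,\dots,0,2-c)$.
\end{enumerate}
\end{example}

One might hope to replace the class of all ladders by a short list. Our second result (Theorem \ref{thm:borel}) is that this is impossible: strong $2$-stability is exactly as complicated as well-foundedness of trees. In particular, no countable Boolean combination of excluded sub-hypergraph conditions is equivalent to it.

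Our third result is that a short list does exist in $\F_p^n$. Terry and Wolf proved that stable sets admit linear regularity with no irregular cosets \cite{TW19} (see \cite{CPT20} for arbitrary finite groups). At the quadratic level they proved that, for $\NFOP_2$ sets, the irregular atoms can be confined to a few linear atoms \cite{TW21a}. The example of Green and Sanders \cite{GS15} stands in the way of removing them altogether. Theorem \ref{thm:groups} shows that for sets of bounded $\VC_d$-dimension, in every degree $d<p$, the evident variants of this example are the only obstacle.

We treat only the strong form of regularity. We do not characterize the perfect form from \cite{CT25}, which implies it, or binary error, which it implies.

The proof of Theorem \ref{thm:ladder} uses the limit theory of Elek and Szegedy \cite{ES12} and their density point argument. It also uses a duality in the spirit of the one between thickness and bistochastic measures, due to Vershik, Zatitskiy and Petrov \cite{VZP14} (see \cite{GKZ20} for more variables). Two further steps turn the resulting measures into a configuration. The first moves all information carried by the faces onto the vertices, by the additive secret sharing familiar from cryptography. The second makes the pattern exact. It shows that in a proper closed family the edge set of the limit is, up to a null set, a countable union of cylinder intersections. This can be compared with the approximation theorem of \cite{CT20} and with Simon's theorem on borders of $\VC$-sets \cite{Sim17}.

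\section{Latin ladders (and strong stability in every arity)}

\begin{theorem}\label{thm:ladder}
Let $k\geq2$. A closed family of $k$-hypergraphs is strongly $(k-1)$-stable if and only if it contains no Latin ladder.
\end{theorem}

\subsection{Approximations, ultraproducts and samples}

A \emph{face set} is a subset of some $X_{-i}$, and a \emph{cylinder intersection} is a set $\bigcap_iA_i$ with $A_i\subseteq X_{-i}$. For a hypergraph $H$ with edge set $E$, let $\err_{N,\eps}(H)$ be the least value of
\[\mu\Big((E\mathbin{\triangle} D)\setminus\bigcup_iB_i\Big),\]
where the $B_i\subseteq X_{-i}$ satisfy $\sum_i\mu(B_i)\leq\eps$, and $D$ is a union of cells for some partitions of the $X_{-i}$ into at most $N$ parts each.

\begin{lemma}\label{lem:seq}
A family $\cH$ is strongly $(k-1)$-stable if and only if, for every $\eps>0$ and every sequence $H_s\in\cH$, there is $N$ with $\liminf_s\err_{N,\eps}(H_s)=0$.
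\end{lemma}
\begin{proof}
Suppose $F(N):=\frac12\liminf_s\err_{N,\eps}(H_s)$ is positive for every $N$. Strong stability, applied to $\eps/k$ and $F$, would give a single $b$ with $\err_{b,\eps}(H_s)\leq F(b)$ for infinitely many $s$. This is impossible.

Conversely, suppose strong stability fails for $\eps$ and $F$, and choose $H_s\in\cH$ with no suitable partitions having $b\leq s$. Assume that $\err_{N,\eps/2}(H_s)\to0$ along a subsequence. Put $S_{i,0}=B_i$, remove it from the other parts, and pass to a further subsequence along which the measure of every cell converges. The hypergraph removal lemma \cite{Tao06} says that a cylinder intersection of measure $o(1)$ can be made empty by removing a set of measure $o(1)$ from each of its $k$ face sets. Apply it to the cells with limiting measure $0$, and add the removed faces to the $S_{i,0}$. The other cells keep a positive limiting measure, so the density of $E$ on each is within $o(1)$ of $0$ or $1$. For large $s$ this contradicts the choice of $H_s$.
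\end{proof}

If $H'$ arises from $H$ by replacing each vertex of $X_i$ with $r_i$ copies, then
\begin{equation}\label{eq:blow}
\err_{N,3\eps}(H)\leq3\err_{N,\eps}(H').
\end{equation}
To see this, restrict an optimal approximation of $H'$ to one random copy of each vertex and apply Markov's inequality.

Now let $H_s$ have all its parts equal to $V_s$, where $|V_s|\to\infty$. Let $V=\prod_sV_s/\cU$ be a non-principal ultraproduct, with Loeb measure $\mu$ on its powers, and let $E\subseteq V^k$ be the ultraproduct of the edge sets. For $e\subseteq[k]$, let $\cB_e$ be the $\sigma$-algebra of measurable sets depending only on the coordinates in $e$. Every measurable set differs from an internal one by a null set, and Fubini's theorem holds.

If $\lim_\cU\err_{N,\eps}(H_s)=0$, then outside face sets of total measure at most $\eps$, the set $E$ agrees almost everywhere with a union of cells of measurable partitions into at most $N$ parts. The converse holds when the total measure is less than $\eps$.

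We write $\Ca=\F_2^{\N}$, with its Haar measure, in place of $[0,1]$. A \emph{cube of level $n$} in a finite power of $\Ca$ is obtained by fixing the first $n$ digits of every coordinate. Density points are taken with respect to cubes.

\begin{fact}[Euclidean correspondence \cite{ES12}]\label{fact:ES}
Given countably many measurable subsets of $V^k$, there are maps $\phi_e:V^k\to\Ca$, for $\emptyset\neq e\subseteq[k]$, with the following properties. Each $\phi_e$ is $\cB_e$-measurable, uniformly distributed, and independent of $\bigvee_{e'\subsetneq e}\cB_{e'}$. Each of the given sets is almost everywhere the preimage of a measurable set under $\phi=(\phi_e)_e$.
\end{fact}

Take variables $x_{i,a}\in V$ for $i\in[k]$ and $a\in[m]$. A \emph{partial tuple} is a non-empty set $S=\{(i,a_i):i\in e\}$, and we put $\phi_S=\phi_e((x_{i,a_i})_{i\in e})$. Freezing the variables outside $S$ shows that $\phi_S$ is independent of the $\sigma$-algebra generated by the sets that omit at least one variable of $S$. Listing the partial tuples by increasing size, we see that all the $\phi_S$ are independent. In the same way, $(\phi_{e'})_{e'\not\subseteq e}$ is independent of $\cB_e$. Hence, if one of the given sets lies in $\cB_e$, it is almost everywhere a function of $(\phi_{e'})_{e'\subseteq e}$.

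Write $E=\phi^{-1}(W)$. The \emph{$W$-sample} on $[m]^k$ is obtained by choosing independent uniform $\xi_S\in\Ca$ for all partial tuples $S$, and making $a$ an edge when $(\xi_{a|e})_e\in W$. Call a family \emph{universal} if it contains every $k$-hypergraph up to isomorphism.

\begin{lemma}\label{lem:sample}
Suppose all the $H_s$ belong to a closed family $\cH$.
\begin{enumerate}
\item Every hypergraph that has positive probability as a $W$-sample belongs to $\cH$.
\item If $\cH$ is not universal then, up to a null set, $W$ does not depend on the coordinate indexed by $[k]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By independence of the $\phi_S$, such a hypergraph is a pullback of $E$. By \L o\'s' theorem it is a pullback of some $H_s$.

(2) Let $K$ be the set of values of the other coordinates over which the fiber of $W$ has measure strictly between $0$ and $1$, and suppose $\mu(K)>0$. Take a cube in which $K$ has density greater than $1-m^{-k}$. Condition each $\xi_S$ with $|S|<k$ to lie in the corresponding side of this cube. With positive probability all $m^k$ tuples then land in $K$. The $\xi_S$ with $|S|=k$ are independent, so every hypergraph on $[m]^k$ has positive probability. By (1), $\cH$ is universal.
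\end{proof}

\subsection{Ladders obstruct regularity}

The next proposition, together with Lemma \ref{lem:seq}, gives one direction of Theorem \ref{thm:ladder}.

\begin{prop}\label{prop:obstruct}
Suppose that, for each $s$, the hypergraph $H_s$ realizes a fixed ladder of density $\delta$ to height $s$. Then $\liminf_s\err_{N,\delta/4}(H_s)>0$ for every $N$.
\end{prop}
\begin{proof}
Otherwise take an ultraproduct along which the error tends to $0$. There are face sets of total measure at most $3\delta/4$, which include the marked faces and have union $B$, such that $E\setminus B$ agrees almost everywhere with a finite disjoint union $D$ of cylinder intersections.

Each point of $V$ has a prefix in $\Sigma_j$ for every $j\in\N$. Let $\lambda_j^c$ be the measure on $V^k$ whose density is $m_j$ on the tuples extending an element of $L_j^c$, and $0$ elsewhere. Its total mass is at least $\delta$. As $L_j^c$ is Latin, the marginal of $\lambda_j^c$ on each face is at most $\mu$, and hence so is its marginal on each vertex. Therefore
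\[\lambda_j^0(D)=0\quad\text{and}\quad\lambda_j^1(D)\geq\delta/4\qquad\text{for all }j.\]
We obtain a contradiction by showing that $\lambda_j^1(C)-\lambda_j^0(C)\to0$ for every cylinder intersection $C=\bigcap_iA_i$.

Apply Fact \ref{fact:ES} to the $A_i$. Each $A_i$ can be approximated in measure by the preimage of a finite union of cubes in the coordinates $e\not\ni i$. By the bound on the marginals, this changes $\lambda_j^c(C)$ by a small amount, uniformly in $j$. It therefore suffices to consider integrals of products $\prod_e\psi_e(\phi_e)$ with $0\leq\psi_e\leq1$.

The density of $\lambda_j^c$ is a finite sum of products of functions of single prefixes. So the factors with $|e|\geq2$ integrate out to constants, and each factor $\psi_{\{i\}}(\phi_{\{i\}})$ may be replaced by its conditional expectation given all the prefixes of $x_i$. That conditional expectation can be approximated in $L^1$ by a $[0,1]$-valued function of the prefix of some length $j_0$, again with an error uniform in $j$. For $j>j_0$, the second condition in Definition \ref{def:ladder} says that $\lambda_j^0$ and $\lambda_j^1$ agree on functions of these prefixes.
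\end{proof}

\subsection{Finding a ladder}

Let $\Omega=\Ca^I$ for a finite set $I=I_1\cup\dots\cup I_k$. Here an $i$-th face set is a measurable set depending only on the coordinates in $I_i$. For $\Omega=\Ca^k$ we always take $I_i=[k]\setminus\{i\}$. Given $g\geq0$ on $\Omega$, let $M_ig$ be its integral over the coordinates outside $I_i$. Call $g$ \emph{Latin} if $M_ig\leq1$ for all $i$. In that case $\int_Bg\leq\mu(B)$ for every face set $B$.

\begin{lemma}\label{lem:dual}
Let $W_0,W_1\subseteq\Omega$ be measurable and let $n\geq0$. There are Latin functions $g_0,g_1$, with $g_c$ vanishing outside $W_c$, and face sets $B_1,\dots,B_k$ such that $\sum_i\mu(B_i)\leq4k\int g_0$ and, for each cube $Q$ of level $n$:
\begin{enumerate}
\item $\int_Qg_0=\int_Qg_1$;
\item one of $W_0\cap Q$ and $W_1\cap Q$ is covered by $\bigcup_iB_i$ up to a null set.
\end{enumerate}
\end{lemma}
\begin{proof}
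Start with $g_0=g_1=0$ and repeat the following step. Let $B_i=\{M_i(g_0+g_1)\geq1/2\}$, let $G$ be the complement of $\bigcup_iB_i$, and let $r_Q=\min_c\mu(W_c\cap Q\cap G)$. For each $Q$ with $r_Q>0$, add to $g_c$ the multiple of the characteristic function of $W_c\cap Q\cap G$ that has integral $r_Q/2$.

The total increment of $g_c$ in one step is at most $1/2$ everywhere and vanishes on every $B_i$. So $g_c$ remains Latin, and (1) is preserved. In particular $\int g_c\leq1$ throughout, which forces $r_Q\to0$. The functions $g_c$ and the sets $B_i$ increase, and we take their limits. Then (2) follows from $r_Q\to0$, and Markov's inequality gives $\mu(B_i)\leq4\int g_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ladder}]
It remains to find a ladder in a closed family $\cH$ that is not strongly $(k-1)$-stable. A universal family contains the ladder of Example \ref{ex:ladders}(3), so assume that $\cH$ is not universal.

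By Lemma \ref{lem:seq} and \eqref{eq:blow}, there are $\eps>0$ and $H_s\in\cH$, with all parts equal to $V_s$ and $|V_s|\to\infty$, such that $\liminf_s\err_{N,\eps}(H_s)>0$ for every $N$. Form the ultraproduct and write $E=\phi^{-1}(W)$. By Lemma \ref{lem:sample} we may take $W\subseteq\Omega=\Ca^I$, where $I$ consists of the non-empty proper subsets of $[k]$. Let $I_i=\{e\in I:i\notin e\}$, let $W_1=W$ and $W_0=\Omega\setminus W$, and put $\alpha=\eps/4k$.

\begin{claim}\label{cl:pair}
For every $n$ there are Latin functions $g_0,g_1$, vanishing outside $W_0,W_1$ respectively, which have equal integrals over every cube of level $n$ and satisfy $\int g_0\geq\alpha$.
\end{claim}
\begin{proof}
Apply Lemma \ref{lem:dual}. If $\int g_0<\alpha$, then $W$ is almost everywhere constant on each cube of level $n$, outside face sets of total measure less than $\eps$. These cubes are the non-empty cells of finite partitions of the faces. Pulling back along $\phi$ gives $\lim_\cU\err_{N,\eps}(H_s)=0$ for some $N$, a contradiction.
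\end{proof}

Next we replace $W$ by a set that has only vertex coordinates.

\begin{claim}\label{cl:share}
There is a measurable partition $\Ca^k=U_0\sqcup U_1$ such that:
\begin{enumerate}
\item Claim \ref{cl:pair} holds with $U_0,U_1$ in place of $W_0,W_1$;
\item for every $m$ and almost every choice of $u_{i,a}\in\Ca$ ($i\in[k]$, $a\in[m]$), the hypergraph $\{a\in[m]^k:(u_{1,a_1},\dots,u_{k,a_k})\in U_1\}$ belongs to $\cH$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $Y_i$ be the set of families $u_i=(u_i^e)$ of elements of $\Ca$, indexed by the $e\in I$ that contain $i$. Interleaving digits identifies $Y_i$ with $\Ca$. Define $\sigma:\prod_iY_i\to\Omega$ by
\[\sigma(u)_e=\sum_{i\in e}u_i^e,\]
with addition in $\F_2^{\N}$. This map preserves measure. Put $U_c=\sigma^{-1}(W_c)$.

For (1) we use the functions $g_c\circ\sigma$. Fix $u_j$ for all $j\neq i$ and let $u_i$ be uniform. The coordinates $\sigma(u)_e$ with $i\notin e$ are then fixed, and those with $i\in e$ are independent and uniform. So $M_i(g_c\circ\sigma)$ takes the same values as $M_ig_c$, and $g_c\circ\sigma$ is Latin. If instead we fix the first $n$ digits of every $u_i^e$, then $\sigma(u)$ is uniform on a cube of level $n$. So $g_0\circ\sigma$ and $g_1\circ\sigma$ have equal integrals over these sets. They are cubes of level at least $n$ in $\Ca^k$, which proves (1).

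For (2), almost surely each of the $m^k$ points $\sigma(u_{1,a_1},\dots,u_{k,a_k})$ is a density point of the set $W_c$ containing it. Choose $n$ so that, in the cube of level $n$ around each of these points, that set has density greater than $1-m^{-k}$. For a partial tuple $S$ with index set $e\in I$, put $\xi_S^*=\sum_{(i,a)\in S}u_{i,a}^e$. Condition the $W$-sample on the event that every $\xi_S$ has the same first $n$ digits as $\xi_S^*$. This event has positive probability, and under it each tuple is uniform in its cube. By the union bound, the sample equals our hypergraph with positive probability. Now apply Lemma \ref{lem:sample}(1).
\end{proof}

\begin{claim}\label{cl:exact}
Up to a null set, each $U_c$ is a countable union of cylinder intersections.
\end{claim}
\begin{proof}
Among the countable unions of cylinder intersections that are almost contained in $U_c$, take one of maximal measure, and let $K$ be the rest of $U_c$. Every cylinder intersection almost contained in $U_c$ then meets $K$ in a null set. Suppose that $\mu(K)>0$.

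Let $Q$ be a cube in which $K$ has density greater than $1/2$. Apply Lemma \ref{lem:dual} inside $Q$, with normalized measure, with $n=0$, and with both sets equal to $U_{1-c}\cap Q$. The cylinder intersection $Q\setminus\bigcup_iB_i$ is almost contained in $U_c$, so it almost misses $K$. Hence the $B_i$ have total relative measure greater than $1/2$, and $\int g_0\geq1/8k$. Normalizing, we obtain a probability density $g_Q$ on $U_{1-c}\cap Q$ whose face marginals are at most $8k$, relative to the uniform measure on $Q$.

Fix $m$. For $P\subseteq[m]^k$, let the \emph{target} of $a\in[m]^k$ be $U_{1-c}$ if $a\in P$, and $K$ otherwise. We show by induction on $|P|$ that, for a positive measure set of configurations $(u_{i,a})$, every tuple lies in its target. For $P=\emptyset$, sample all the points from the sides of a cube in which $K$ has density greater than $1-m^{-k}$.

Suppose the statement holds for $P$, and let $t\notin P$. Choose a configuration in which every tuple is a density point of its target. Choose $n$ so that each target has density greater than $1-1/(8km^k)$ in the cube of level $n$ around its tuple. Let $Q$ be the cube around the tuple indexed by $t$. Resample the $k$ points of that tuple jointly according to $g_Q$. Resample every other point independently and uniformly, keeping its first $n$ digits.

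The tuple indexed by $t$ now lies in $U_{1-c}$. Any other tuple shares at most $k-1$ points with it, so its distribution is at most $8k$ times the uniform one on its cube. It therefore misses its target with probability less than $m^{-k}$. The new configuration has an absolutely continuous distribution, so the statement holds for $P\cup\{t\}$.

By Claim \ref{cl:share}(2), $\cH$ is universal. This contradicts our assumption.
\end{proof}

Put $\delta=\alpha/2k$ and $\eta=\delta/4$. Claim \ref{cl:exact} involves countably many face sets. Approximate them by clopen face sets, with errors of total measure at most $\eta$, and let $B_i$ be the union of the errors on the $i$-th face. With $B=\bigcup_iB_i$, we obtain open sets $O_0,O_1\subseteq\Ca^k$ such that
\begin{equation}\label{eq:open}
\sum_i\mu(B_i)\leq\eta,\qquad O_c\setminus B=U_c\setminus B\ \text{ almost everywhere.}
\end{equation}

We now construct levels $0=n_0<n_1<\cdots$ and a ladder with $\Sigma_j=\F_2^{n_j}$, such that every element of $L_j^c$ is a cube contained in $O_c$. Given $n_{j-1}$, take $g_0,g_1$ from Claim \ref{cl:share}(1) for this level. By \eqref{eq:open} and the Latin property, $g_c$ has mass at most $\eta$ outside $O_c$. Choose $m\geq n_{j-1}$ so that, for both $c$, the cubes of level $m$ contained in $O_c$ carry all but $2\eta$ of the mass of $g_c$. For such a cube $Q$ and for $n>m$, let
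\[t_c(Q)=\Big\lfloor\frac{2^{n(k-1)}}{k}\int_Qg_c\Big\rfloor,\]
and let $t_c(Q)=0$ for the other cubes of level $m$.

A \emph{line} is the set of cubes of level $m$ with a given face. The set $Z=\{z\in(\F_2^{n-m})^k:\sum_iz_i=0\}$ has size $2^{(n-m)(k-1)}$. Since $g_c$ is Latin, the numbers $t_c(Q)$ sum to at most $|Z|/k$ along each line. Each cube lies on $k$ lines. We can therefore greedily assign $t_c(Q)$ elements of $Z$ to each $Q$, so that distinct cubes on a common line receive disjoint sets.

Append the assigned suffixes to the words defining $Q$, and call the resulting set of tuples $L^c\subseteq(\F_2^n)^k$. Two tuples of $L^c$ differing in exactly one coordinate would have the same suffix and would lie in distinct cubes on a common line. So $L^c$ is Latin. Summing over the cubes $R$ of level $n_{j-1}$, on which $g_0$ and $g_1$ have equal integrals, we get
\[\sum_R\min\big(|L^0\cap R|,|L^1\cap R|\big)\geq\frac{\alpha-4\eta}{k}\,2^{n(k-1)}-2^{mk}.\]
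Since $4\eta\leq\alpha/4$, this is at least $\delta2^{n(k-1)}$ for large $n$. Let $n_j$ be such an $n$, and obtain $L_j^0,L_j^1$ by deleting the surplus in each $R$.

Finally, fix $s$. For each $i\in[k]$ and $a\in\Sigma_s$, choose $u_{i,a}$ independently and uniformly among the points of $\Ca$ extending $a$. Almost surely the hypergraph induced by $U_1$ belongs to $\cH$, and no tuple falls in the null sets of \eqref{eq:open}. Mark the faces that land in one of the $B_i$. Their expected number is at most $\eta m_s^{k-1}$, so with positive probability there are at most $\frac{\delta}{2}m_s^{k-1}$ of them. A tuple that has no marked face and extends an element of $L_j^c$ lands in $O_c\setminus B$, hence in $U_c$. So $\cH$ contains the ladder.
\end{proof}

\section{No Borel characterization of strong $2$-stability}

The closed families of $3$-hypergraphs form a compact metrizable space, in which the conditions $H\in\cH$ define the subbasic clopen sets.

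\begin{theorem}\label{thm:borel}
The strongly $2$-stable closed families form a coanalytic set, and every coanalytic subset of a Polish space is Borel reducible to it. In particular, it is not Borel.
\end{theorem}

We use a Green--Sanders type construction over Latin squares that are far from group tables. A Latin square has \emph{girth greater than $g$} if every set of $v$ rows, columns and symbols with $3<v\leq g$ spans at most $v-3$ triples. Kwan, Sah, Sawhney and Simkin proved that, for every $g$, such squares exist of all sufficiently large orders \cite[Theorem 1.4]{KSSS23}.

Call a Latin set of triples \emph{sparse} if any $t\geq2$ of its triples cover at least $t+3$ vertices. In a square of girth greater than $g$, the triples on any set of at most $g$ vertices form a sparse set.

\subsection{An inequality for sparse Latin sets}

With exponent $2/3$, the following inequality holds for every Latin set. Sparsity allows a smaller exponent.

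\begin{lemma}\label{lem:theta}
There is an absolute constant $\theta<2/3$ such that, for every finite sparse $L$ and all non-negative weights $\mu,\nu,\rho$ on its three parts,
\[\sum_{(a,b,c)\in L}(\mu_a\nu_b\rho_c)^\theta\leq\Big(\sum_a\mu_a\sum_b\nu_b\sum_c\rho_c\Big)^\theta.\]
\end{lemma}
\begin{proof}
Normalize the three total weights to be $1$. Call $\mu_a\nu_b\rho_c$ the weight of the triple $(a,b,c)$, and let $S(t)$ be the sum of the $t$-th powers of these weights.

By Hall's theorem we can assign to each triple one of its vertices, injectively. Among the triples that are assigned their first vertex, the $a$'s are distinct and so are the pairs $(b,c)$. By Cauchy--Schwarz these triples contribute at most $1$ to $S(1/2)$. Treating the other two vertices in the same way gives $S(1/2)\leq3$.

Put $s_0=20^{-5}$. Suppose first that some triple $(a,b,c)$ has weight $1-s$ with $s\leq s_0$. The other vertices of each part then have total weight at most $s$. The other triples through $a$ form a matching, so they contribute at most $s$ to $S(1/2)$. The same holds for $b$ and for $c$. By the bound just proved, the triples avoiding $a,b,c$ contribute at most $3s^{3/2}\leq3s$. Hence, for $3/5\leq t\leq2/3$,
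\[S(t)\leq(1-s)^t+3s^{2t}+(3s)^{2t}\leq1-\tfrac35s+12s^{6/5}\leq1.\]

Now suppose that all triples have weight at most $1-s_0$. We claim that $S(2/3)\leq1-\kappa$ for an absolute constant $\kappa>0$. As $\log S$ is convex and $S(1/2)\leq3$, this gives $S(\theta)\leq1$ for a fixed $\theta\in[3/5,2/3)$, which finishes the proof.

If the claim fails, take a sequence of examples with $\liminf S(2/3)\geq1$. Label each part by positive integers in order of decreasing weight, and pass to a subsequence along which the weights and the sets $L$ converge pointwise. The triples involving a label greater than $M$ have weight at most $1/M$, so they contribute at most $3M^{-1/6}$ to $S(2/3)$. The limit is therefore a sparse Latin set, possibly infinite, with $S(2/3)\geq1$ and with total weight at most $1$ on each part. However,
\[(\mu_a\nu_b\rho_c)^{2/3}\leq\tfrac13(\mu_a\nu_b+\mu_a\rho_c+\nu_b\rho_c),\]
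and the right side sums to at most $1$ because the set is Latin.

So equality holds throughout. This means that each part has total weight $1$, and that any two vertices of positive weight from different parts lie in a triple with $\mu_a=\nu_b=\rho_c$. The vertices of positive weight thus span a Latin square of some finite order $m$, and they all have weight $1/m$. Since $m^2+3>3m$, sparsity forces $m=1$. Then some triple has weight $1$, a contradiction.
\end{proof}

\subsection{Towers of Latin squares}

Let $L_1,\dots,L_r$ be Latin squares of orders $q_1,\dots,q_r\geq2$. For words $x,y,z\in[q_1]\times\dots\times[q_r]$, let $\ell(x,y,z)$ be the largest $\ell\leq r$ such that $(x_j,y_j,z_j)\in L_j$ for all $j\leq\ell$. The \emph{tower} of these squares is the hypergraph whose edges are the triples with $\ell(x,y,z)$ odd.

\begin{lemma}\label{lem:tower}
For all $\eps>0$ and $q\geq1$ there is $N$ with the following property. Let $\gamma>0$ and $r_0\leq r$. Suppose that $q_1\cdots q_{r_0}\leq q$, and that $L_j$ has girth greater than $3/\gamma$ for all $j>r_0$. Then every pullback $H$ of the tower satisfies $\err_{N,\eps}(H)\leq3\gamma$.
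\end{lemma}
\begin{proof}
The pullback induces probability measures $\mu,\nu,\rho$ on the three parts of the tower, and it suffices to approximate the tower with respect to these. The measure of a word $u$ is the measure of the set $[u]$ of its extensions in the relevant part. Choose $0<\eta\leq1$ with $2q^2\eta^{2/3-\theta}\leq\eps$, and call a word \emph{heavy} if its measure is at least $\eta$.

A \emph{knot} is a triple $\tau=(u,v,w)$ of words of equal length with $(u_j,v_j,w_j)\in L_j$ at every position $j$. Put $\omega(\tau)=\mu[u]\nu[v]\rho[w]$. The knots form a tree under extension. Let $\mathcal M$ be the antichain of minimal knots having a word that is not heavy. Let $\mathcal M'$ consist of those members of $\mathcal M$ whose three words all have measure at least $\gamma$.

Consider a knot $\tau$ of length at least $r_0$, and those of its children whose three words have measure at least $\gamma$. They use at most $3/\gamma$ letters in all, so their last letters form a sparse set. By Lemma \ref{lem:theta}, the sum of $\omega^\theta$ over these children is at most $\omega(\tau)^\theta$. There are at most $2q^2$ knots of length at most $r_0$, so
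\[\sum_{\tau\in\mathcal M'}\omega(\tau)^\theta\leq2q^2.\]
For each $\tau\in\mathcal M'$, discard whichever of $[u]\times[v]$, $[u]\times[w]$ and $[v]\times[w]$ has the least measure. That measure is at most $\omega(\tau)^{2/3}\leq\eta^{2/3-\theta}\omega(\tau)^\theta$. So the discarded faces have total measure at most $\eps$.

Given $x$ and $y$, the knots whose first two words are prefixes of $x$ and $y$ form a chain, and at most one of them is in $\mathcal M$. So the triples extending a member of $\mathcal M$ with $\rho[w]<\gamma$ have measure at most $\gamma$. By symmetry, the triples extending a member of $\mathcal M\setminus\mathcal M'$ have measure at most $3\gamma$. These triples make up the error.

Every remaining triple $(x,y,z)$ with no discarded face has heavy prefixes of length $\ell(x,y,z)$. In each part, choose at most $1/\eta$ words of length $r$ such that every heavy word is a prefix of one of them. Let $h_x$ be the length of the longest heavy prefix of $x$, and let $\hat x$ be a chosen word extending that prefix. Define $h_y,\hat y,h_z,\hat z$ in the same way. For the remaining triples,
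\[\ell(x,y,z)=\min\big(h_x,\,h_y,\,h_z,\,\ell(\hat x,\hat y,\hat z)\big).\]
The last term takes values in a set $\Delta$ of size at most $\eta^{-3}$. Partition the pairs $(x,y)$ according to $\hat x$ and $\hat y$, the parities of $h_x$ and $h_y$, and how $h_x$ and $h_y$ compare with each other and with the elements of $\Delta$. Partition the other two faces likewise. The number of parts is bounded in terms of $\eta$, and the cell of a triple determines the parity of the minimum above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:borel}]
The definition of strong $2$-stability consists of a universal quantifier over $F$, which may be taken rational-valued, followed by a Borel condition. So the set is coanalytic. It remains to reduce to it the set of well-founded trees on $\N$, which is complete coanalytic \cite{Kec95}.

Fix an injection $g:\N^{<\N}\to\N$ that is increasing along extensions. For each non-empty sequence $t$, fix a Latin square $L_t$ of order at least $2$ and girth greater than $g(t)$. For $t$ of length $r$, let $H_t$ be the tower of $L_{t|1},\dots,L_{t|r}$. For a tree $T$, let $\cH_T$ be the closure of $\{H_t:t\in T\}$. The map $T\mapsto\cH_T$ is Borel, because each set $\{T:H\in\cH_T\}$ is open.

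Suppose that $T$ has an infinite branch, and let $L_1,L_2,\dots$ be the squares along it. Obtain a square $L_j'$ disjoint from $L_j$ by cyclically permuting the symbols. Group the letters in pairs, and consider the sets
\[L_1\times\dots\times L_{2j-2}\times L_{2j-1}'\times L_{2j}\quad\text{and}\quad L_1\times\dots\times L_{2j-2}\times L_{2j-1}\times L_{2j}'.\]
They form a ladder of density $1$. We have $\ell=2j-2$ on extensions of the first set and $\ell=2j-1$ on extensions of the second. So $\cH_T$ contains this ladder, and is not strongly $2$-stable.

Suppose that $T$ is well-founded, and take a sequence of pullbacks of towers $H_{t_s}$ with $t_s\in T$. Some node $u$ is a prefix of infinitely many $t_s$, while none of its children is. Restrict to those $s$. The squares up to $u$ are then fixed, and the least girth of the squares after $u$, if there are any, tends to infinity. By Lemma \ref{lem:tower}, for each $\eps$ there is $N$ such that $\err_{N,\eps}$ tends to $0$ along this subsequence. By Lemma \ref{lem:seq}, $\cH_T$ is strongly $2$-stable.
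\end{proof}

\begin{cor}
\begin{enumerate}
\item For every countable set of ladders in arity $3$, there is a closed family that contains none of them and is not strongly $2$-stable.
\item There is a closed family of $3$-hypergraphs that satisfies the definition of strong $2$-stability for every constant function $F$, but is not strongly $2$-stable.
\end{enumerate}
\end{cor}
\begin{proof}
Omitting countably many given ladders is a Borel condition, and so is regularity for all constant $F$. Both follow from strong $2$-stability, so by Theorem \ref{thm:borel} neither implies it.
\end{proof}

\section{A single ladder for subsets of $\F_p^n$}

Fix a prime $p$ and an integer $1\leq d<p$, and let $k=d+1$. The \emph{sum hypergraph} $H(A)$ of $A\subseteq\F_p^n$ consists of the $k$-tuples whose sum is in $A$. A family of such sets has \emph{bounded $\VC_d$-dimension} exactly when the closure of its sum hypergraphs is not universal. A \emph{restriction} of $A$ is its preimage under an injective affine map.

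The \emph{rank} of a polynomial of degree $e$ is the least number of polynomials of smaller degree of which it is a function. Non-zero linear forms have infinite rank, and the zero polynomial has rank $0$. A \emph{factor} of complexity $C$ is a list of $C$ homogeneous polynomials with degrees in $[d]$. Its \emph{atoms} are the non-empty joint level sets. Its rank is the least rank of a non-trivial linear combination of members of equal degree.

\begin{definition}
A set $B\subseteq\F_p^m$ is a \emph{Green--Sanders set of height $m$} if:
\begin{itemize}
\item for $w\neq0$, whether $w\in B$ depends only on the position and value of the first non-zero coordinate of $w$;
\item the standard basis vector $e_i$ is in $B$ exactly when $i$ is odd.
\end{itemize}
\end{definition}

For odd $p$, the original example of \cite{GS15} is the set of vectors whose first non-zero coordinate is $1$. It takes this form after negating the even coordinates. The sum hypergraphs of all Green--Sanders sets of height $2s$ realize, to height $s$, one and the same ladder $\Lambda_p$ of density $1$. It has $\Sigma_j=\F_p^{2j}$, and $L_j^c$ is the set of tuples with sum $e_{2j-c}$.

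\begin{theorem}\label{thm:groups}
Let $\cA$ be a family of subsets of the spaces $\F_p^n$ that has bounded $\VC_d$-dimension and is closed under restrictions. The following are equivalent.
\begin{enumerate}
\item For some $m$, the family $\cA$ contains no Green--Sanders set of height $m$.
\item For all $F:\N\to(0,1]$ and $R:\N\to\N$ there is $C_0$ such that each $A\in\cA$ admits a factor, of complexity $C\leq C_0$ and rank at least $R(C)$, on \emph{every} atom of which the density of $A$ is less than $F(C)$ or greater than $1-F(C)$.
\item Statement \textup{(2)} holds for constant functions $F$.
\item The family $\{H(A):A\in\cA\}$ is strongly $d$-stable.
\end{enumerate}
\end{theorem}

Write $\zeta=e^{2\pi i/p}$, and let $D_h$ denote the additive derivative. We use two known results.

\begin{fact}\label{fact:poly}
\begin{enumerate}
\item \textup{(\cite{BTZ10,TZ10})} If $|f|\leq1$ and the Gowers norm $\|f\|_{U^{d+1}}$ is at least $\beta>0$, then $|\mathbb E f\zeta^{-P}|\geq c(\beta,p)>0$ for some polynomial $P$ of degree at most $d$.
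\item \textup{(\cite[Theorem 1.7]{GT09})} If $P$ has degree $e<p$ and $|\mathbb E\zeta^P|\geq\beta>0$, then the rank of $P$ is bounded in terms of $\beta$ and $p$.
\end{enumerate}
\end{fact}

Applying (2) to the form $D_{h_1}\cdots D_{h_e}P$ and restricting to the diagonal shows that the same conclusion holds if $\mathbb E_h\zeta^{D_{h_1}\cdots D_{h_e}P}\geq\beta$.

\begin{proof}[Proof of Theorem \ref{thm:groups}]
(1)$\Rightarrow$(2). Suppose that (2) fails for $F$ and $R$. Choose $A_s\subseteq V_s=\F_p^{n(s)}$ in $\cA$ with no suitable factor of complexity at most $s$. The coordinate functions form a suitable factor, so $n(s)\to\infty$. Let $A\subseteq V$ be the ultraproduct. A \emph{limit polynomial} is an ultraproduct of polynomials of degree at most $d$.

\begin{claim}\label{cl:meas}
Up to a null set, $A$ lies in the $\sigma$-algebra $\mathcal Z$ generated by the limit polynomials.
\end{claim}
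\begin{proof}
Let $f=1_A-\mathbb E(1_A\mid\mathcal Z)$. It agrees almost everywhere with the ultralimit of some functions $f_s$ bounded by $1$. Since $f$ is orthogonal to $\zeta^P$ for every limit polynomial $P$, Fact \ref{fact:poly}(1) gives $\lim_\cU\|f_s\|_{U^k}=0$. By the Gowers--Cauchy--Schwarz inequality, $f(x_1+\dots+x_k)$ is orthogonal to every cylinder intersection. By Lemma \ref{lem:sample}(2), $1_A(x_1+\dots+x_k)$ lies in the closed linear span of the cylinder intersections. Hence $\int f^2=\int f1_A=0$.
\end{proof}

For each $e\in[d]$, the homogeneous limit polynomials of degree $e$ and bounded rank form a subspace of the space of all homogeneous limit polynomials of degree $e$. Choose a basis of a complement. By induction on the degree, every limit polynomial is a function of finitely many basis elements. By Claim \ref{cl:meas}, $A$ is measurable with respect to an infinite sequence $P_1,P_2,\dots$ of distinct basis elements. For $v=(v_0,\dots,v_m)\in V^{m+1}$, expand
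\[P_j(w_0v_0+\dots+w_mv_m)=\sum_{|\alpha|=\deg P_j}c_{j,\alpha}(v)\,w^\alpha.\]

\begin{claim}\label{cl:equi}
The $c_{j,\alpha}(v)$ are independent and uniformly distributed on $\F_p$.
\end{claim}
\begin{proof}
Let $\Phi=\sum t_{j,\alpha}c_{j,\alpha}$ be a non-trivial finite linear combination. Among the $\alpha$ that occur, choose one with $e=|\alpha|$ maximal, and put $P=\sum_jt_{j,\alpha}P_j$. Differentiate $\Phi$ exactly $\alpha_i$ times in $v_i$, for every $i$. This kills the terms with any other multi-index and leaves $D_{h_1}\cdots D_{h_e}P$. So $e$ applications of Cauchy--Schwarz give
\[|\mathbb E\zeta^\Phi|^{2^e}\leq\mathbb E_h\zeta^{D_{h_1}\cdots D_{h_e}P}.\]
The right side is $0$ because $P$ has unbounded rank.
\end{proof}

In particular, $\pi=(P_j)_j$ is a measure preserving map from $V$ to $\Gamma=\F_p^{\N}$, and $A=\pi^{-1}(A')$ almost everywhere for some measurable $A'$. Let $\Gamma_n$ be the subgroup on which the first $n$ coordinates vanish.

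Suppose that, for some $n$, the set $A'$ is almost everywhere constant on each coset of $\Gamma_n$. Then the components of $P_1,\dots,P_n$ form a suitable factor for $A_s$, for a $\cU$-large set of $s$. This is a contradiction. By compactness there is therefore a point $\gamma\in\Gamma$, every neighborhood of which meets both $A'$ and its complement in positive measure.

Let $m$ be as in (1). We choose $0=n_0<n_1<\dots<n_m$ and $g_i\in\Gamma_{n_{i-1}}$ inductively. First pick $g_i$ so that $\gamma+g_i\in A'$ exactly when $i$ is odd, and so that each $\gamma+tg_i$ with $t\in\F_p^\times$ is a density point of whichever of $A'$ and its complement contains it. The first requirement holds on a set of positive measure, and the second holds almost everywhere. Then pick $n_i$ so that these densities exceed $1-p^{-m}$ in the cosets $\gamma+tg_i+\Gamma_{n_i}$.

Let $\psi(w)=v_0+w_1v_1+\dots+w_mv_m$ for random $v$. Condition on the following event. For each $j\leq n_m$, the polynomial $P_j(\psi(w))$ in $w_1,\dots,w_m$ has constant term $\gamma_j$, has no terms of degree at least $2$, and has $(g_l)_j$ as its coefficient of $w_l$ whenever $j\leq n_l$. By Claim \ref{cl:equi}, this event has positive probability.

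Let $w\neq0$ have its first non-zero coordinate in position $i$. For $j\leq n_i$ we have $(g_l)_j=0$ for all $l>i$, so $P_j(\psi(w))=\gamma_j+w_i(g_i)_j$. For $j>n_i$ the coefficient of $w_i$ is unconstrained. By Claim \ref{cl:equi}, $\pi(\psi(w))$ is thus uniformly distributed on $\gamma+w_ig_i+\Gamma_{n_i}$. By the union bound, with positive probability
\[\psi(w)\in A\iff\gamma+w_ig_i\in A'\qquad\text{for all }w\neq0.\]
Also $\psi$ is almost surely injective. So a Green--Sanders set of height $m$ is a restriction of $A$, and hence of some $A_s$. This contradicts (1).

(2)$\Rightarrow$(3) is immediate.

(3)$\Rightarrow$(1). Let $B$ be a Green--Sanders set of height at least $C+2$, and consider a factor of complexity $C$. Let $U$ be the common kernel of its linear members. Let $i$ be the first position at which some element of $U$ is non-zero, so $i\leq C+1$. Inside the coset $e_{i+1}+U$, the conditions $w_i=1$ and $(w_i,w_{i+1})=(0,1)$ define non-empty affine subspaces of codimension at most $2$. One of them is contained in $B$ and the other is disjoint from it.

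Suppose the rank of the factor is large in terms of $C$. By Fourier expansion and Fact \ref{fact:poly}(2), the non-linear members are then jointly equidistributed, up to a factor $1\pm1/10$, on every affine subspace of codimension at most $C+2$. So on each atom inside $e_{i+1}+U$, the density of $B$ lies between $p^{-2}/2$ and $1-p^{-2}/2$. If (1) fails, it follows that (3) fails for $F=p^{-2}/2$ and a rapidly growing $R$.

(2)$\Rightarrow$(4). If $P$ has degree at most $d$, then $P(x_1+\dots+x_k)$ is a signed sum of the values $P(\sum_{i\in e}x_i)$ over $e\subsetneq[k]$. So the atom of $x_1+\dots+x_k$ is determined by partitions of the faces into $N(C)=p^{2^dC}$ parts, and a factor as in (2) gives $\err_{N(C),\eps}(H(A))\leq F(C)$. If (4) fails, take $\eps$ and a sequence $A_s$ violating the condition of Lemma \ref{lem:seq}. Then (2) fails for $F(C)=\frac12\liminf_s\err_{N(C),\eps}(H(A_s))$.

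(4)$\Rightarrow$(1). If (1) fails, the sum hypergraphs realize $\Lambda_p$ to every height. By Proposition \ref{prop:obstruct} and Lemma \ref{lem:seq}, (4) fails.
\end{proof}

\begin{cor}
Fix $s$, and let $\cA$ be the family of all $A\subseteq\F_p^n$, for all $n$, such that no pullback of $H(A)$ realizes $\Lambda_p$ to height $s$. Then $\cA$ satisfies the degree $d$ regularity lemma without irregular atoms stated in Theorem \ref{thm:groups}(2).
\end{cor}
\begin{proof}
The sum hypergraph of a restriction of $A$ is a pullback of $H(A)$, so $\cA$ is closed under restrictions. The closure of its sum hypergraphs is not universal, and it contains no Green--Sanders set of height $2s$.
\end{proof}

\end{document}
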